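\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\gX}{\mathfrak X}\newcommand{\bt}{\mathbf t}
\newcommand{\bG}{\mathbf G}\newcommand{\bX}{\mathbf X}
\newcommand{\E}{\mathbb E}\newcommand{\sE}{\mathsf E}
\newcommand{\TL}{\mathrm{TL}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}\newcommand{\Om}{\Omega}\newcommand{\om}{\omega}

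\begin{document}
\begin{center}
{\bf\Large Elliptic $q$-KZ Equation and the Massive Scaling Limit\\[1mm] of the Andrews--Baxter--Forrester Models}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
For every $r\ge4$ we prove that the energy sector of the Andrews--Baxter--Forrester model with $r-1$ heights in regime III has a scaling limit. The limit is a Poincar\'e covariant local quantum field theory with a mass gap and infinitely many local conserved currents. Its vacuum is cyclic for the observables of arbitrarily small regions. Its stress tensor is the limit of the lattice energy density and satisfies the $c$-theorem sum rule with $c=1-6/r(r-1)$. The proof rests on a sharp norm estimate for fused face weights and on a uniqueness theorem for the face type $q$-KZ equation at the critical point.
\end{abstract}

\section{Introduction}
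The face type elliptic $q$-KZ equation was found as the equation for the correlation functions of the Andrews--Baxter--Forrester (ABF) models \cite{ABF,FJMMN}. Konno \cite{K} constructed formal solutions for all $\mathfrak{sl}_N$ from traces of vertex operators and elliptic weight functions. A long-standing aim of this theory is to pass to the continuum \cite{Luk,JKM}. Near its critical point, the ABF model in regime III is expected to become a massive relativistic field theory, namely the minimal model of central charge
\begin{equation}\label{c}
c=1-\frac6{r(r-1)}
\end{equation}
perturbed by the field $\phi_{1,3}$ \cite{Huse,Zam,RS}.

For $r=4$, the Ising model, the limit is constructed by free fermions \cite{PT}. The operator algebraic constructions of integrable field theories \cite{Lec,AL,Tan} give local observables for classes of scalar or diagonal $S$-matrices, and do not relate them to a lattice. The form factor series is known to converge for the sinh-Gordon model \cite{Koz}. Recent rigorous work on interacting solvable lattice models treats a massless Gaussian limit \cite{DKLM} and order parameters at fixed lattice spacing \cite{FK}. For $r\ge5$ we know of no construction of the massive theory by any method.

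In this paper we construct it as a limit of the lattice model. We treat the energy sector, which is generated by the Temperley--Lieb algebra. For all $r\ge4$ we prove the following.
\begin{itemize}
\item[1)] The observables, the space-time translations and the powers of the transfer matrix converge, without passing to a subsequence (Theorem \ref{conv}).
\item[2)] The limit is a Poincar\'e covariant local net with a unique vacuum and a mass gap. It has the Bisognano--Wichmann property, and the Reeh--Schlieder property for every double cone (Theorem \ref{net}).
\item[3)] It has local conserved currents for all odd spins (Theorem \ref{fields}).
\item[4)] The lattice energy density converges on the vacuum to the stress tensor. The K\"all\'en--Lehmann measure of the stress tensor has total mass \eqref{c} (Theorem \ref{sumrule}). This is the sum rule of \cite{Car,CFL}.
\end{itemize}
We do not compute the kink $S$-matrix or the multiplicities of the kink states. We do not treat the order parameter fields, nor products of more than two unbounded fields.

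The idea is as follows. The spectral parameter of the elliptic weights runs over a circle, and rotation of this circle is an exact symmetry of the ground state. We rotate a local observable by half a turn. The result is a bounded operator which is localized on the scale of the correlation length, and which creates excitations on the scale of the mass. Such operators need no renormalization.

Several ingredients have a history. The lattice boost and its relation to corner transfer matrices come from \cite{Bax,Th}. Fusion of face weights is due to \cite{DJMO}. The inversion relation was used for excited states in \cite{KZ}, and for quasi-locality in the Hilbert--Schmidt norm in \cite{IMP}. The $q$-KZ equation for critical chains and its reduced form appear in \cite{JM,BJMST}. Translations as limits of transfer matrices are the idea of the light-cone approach \cite{DdV}. Passing from a wedge algebra to a net follows \cite{Bor}, and our maps $S_t$ are endomorphisms of the kind studied in \cite{LW}.

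The plan of the paper is as follows. Section 2 fixes notation. In Section 3 we prove the fusion estimate and describe the ground states. Section 4 contains the uniqueness theorem. In Section 5 we take the scaling limit, and in Section 6 we construct the local fields. Appendix A determines the spectrum of the corner Hamiltonian, which is needed only for the value of $c$.

\section{Preliminaries}
\subsection{Theta functions}
Fix an integer $r\ge4$ and put $\la=\pi/r$. For $x=e^{-\ep}\in(0,1)$ we set
\[
\ell=\pi/\ep,\qquad \mu=4e^{-\pi\ell/2},\qquad \Theta(z)=(z;x^{2r})_\infty(x^{2r}/z;x^{2r})_\infty,
\]
\begin{equation}\label{theta}
[u]={\rm const}\cdot x^{u^2/r-u}\Theta(x^{2u})={\rm const}\cdot\sin\la u\prod_{k\ge1}\bigl(1-2e^{-2k\la\ell}\cos2\la u+e^{-4k\la\ell}\bigr).
\end{equation}
The constants are fixed by $[1]=1$. The number $\mu$ will be the lattice spacing. For $-1<\re u<2$ define
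\[
\log\kappa(u)=\ep\sum_{y\in\ep\Z}\frac{\cosh((r-2)y)\,\sinh(uy)\,\sinh((1-u)y)}{y\,\sinh(ry)\,\cosh y}.
\]
The critical point is $x=1$. There $\ell=\infty$, $[u]=\sin\la u/\sin\la$, and the Riemann sum is replaced by the integral. In all cases $\kappa(1-u)=\kappa(u)$ and $\kappa(u)\kappa(-u)=[1+u][1-u]$.

\subsection{Paths and face weights}
A path of length $n$ is a sequence $(a_0,\dots,a_n)$ in $\{1,\dots,r-1\}$ with $|a_j-a_{j+1}|=1$. These paths form an orthonormal basis of a space $\cV_n$. Let $A_n$ be the algebra of operators on $\cV_n$ which preserve $a_n$. Then $A_n\subset A_{n+1}$, and $A$ denotes the norm closure of the union. Let $A_n^\circ$ and $A^\circ$ be the subalgebras which also preserve $a_0$. For $O\in A_n^\circ$, the operator $1\otimes O\in A^\circ_{n+1}$ acts on $(a_1,\dots,a_{n+1})$.

For a closed path $(a,b,c,d,a)$ the ABF weight is
\[
W(a,b,c,d|u)=\frac1{\kappa(u)}\times\begin{cases}[1-u]&a\ne c,\\ [a\pm u]/[a]&a=c,\ b=d=a\pm1,\\ [u]\sqrt{[a-1][a+1]}/[a]&a=c,\ b\ne d.\end{cases}
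\]
Up to conventions and a gauge, this is the case $N=2$ of the dynamical $R$-matrix of \cite{K}. Let $X_j(u)\in A_{j+1}^\circ$ change $a_j$ to $a_j'$ with the amplitude $W(a_{j-1},a_j,a_{j+1},a_j'|u)$. We use the following standard properties \cite{ABF,FJMMN}.
\begin{itemize}
\item[(W1)] $W$ is symmetric under $a\leftrightarrow c$ and under $b\leftrightarrow d$, and
\[W(a,b,c,d|1-u)=\bigl([b][d]/[a][c]\bigr)^{1/2}\,W(b,c,d,a|u).\]
\item[(W2)] $X_j(0)=1$, $X_j(u)X_j(-u)=1$, $X_j(u)^*=X_j(\bar u)$, and
\[X_j(u)X_{j+1}(u+v)X_j(v)=X_{j+1}(v)X_j(u+v)X_{j+1}(u).\]
\item[(W3)] $W(a,b,c,d|u+i\ell)=\eta_a\eta_c\eta_b^{-1}\eta_d^{-1}W(a,b,c,d|u)$ with $|\eta_a|=1$. Put $\gamma_a=(a^2/r-a)/2$. Then $x^{u(\gamma_a+\gamma_c-\gamma_b-\gamma_d)}W$ is a function of $\zeta=x^u$. As $x\to0$ it tends to $\delta_{bd}\,\zeta^{1-\delta_{ac}}$, locally uniformly in $\zeta\ne0$.
\item[(W4)] $W$ is continuous in $x\in(0,1]$. For each $x$ it is bounded on the closed substrips of $-1<\re u<2$.
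\end{itemize}
In a rectangle of faces, the factors in (W1) and (W3) cancel except at the four corners.

At $x=1$ we have $\kappa(u)X_j(u)=[1-u]+[u]e_j$, where $e_j^2=[2]e_j$ and $e_je_{j\pm1}e_j=e_j$. Let $\TL_n\subset A_n^\circ$ be the unital algebra generated by these matrices $e_1,\dots,e_{n-1}$. Let $\TL$ be the closure of the union.

\subsection{KMS states}\label{kms}
Let $\sigma_t$ be a continuous automorphism group of $A$. We call a state $\om$ KMS if for all $O,O'$ there is a bounded continuous function $F$ on $0\le\re u\le2$, holomorphic inside, with
\[F(it)=\om(O'\sigma_t(O)),\qquad F(2+it)=\om(\sigma_t(O)O').\]
The GNS vector $\Om$ is then separating. Its modular operator $\Delta$ and conjugation $J$ satisfy
\[
\Delta^{it/2}O\Om=\sigma_t(O)\Om,\qquad\Delta^{1/2}O\Om=JO^*\Om,\qquad\|\Delta^{1/4}O\Om\|^2\le\|O\Om\|\,\|O^*\Om\|.
\]
If groups converge pointwise in norm and their KMS states converge weakly, then the limit is KMS and the functions $F$ converge \cite[\S5.3]{BR}.

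\section{The Model at Fixed Temperature}
\subsection{The fusion estimate}
For $|\re u|\le1/2$ set
\[\tau(u)=\prod_{m\in\Z}\Bigl|\tan\frac\pi2(u-im\ell)\Bigr|,\]
keeping only $m=0$ if $x=1$. For each $x_1<1$ there is $\delta>0$ such that
\begin{equation}\label{tau}
\tau(u)\le x^\delta\qquad(|\re u|\le1/4,\ 0<x\le x_1).
\end{equation}
Indeed, at least ${\rm const}\cdot\ep$ of the factors are bounded away from $1$. We also have $\tau(i\ell/2)\le\tanh^2(\pi\ell/4)\le e^{-\mu}$.

Define a conditional expectation $\E:A_{n+1}\to A_n$ by
\[(\E O)_{b,a}=\delta_{a_nb_n}\sum_c[c]\,O_{(b,c),(a,c)}\Big/\sum_c[c],\]
where $c$ runs over the neighbours of $a_n$. At $x=1$ it maps $\TL_{n+1}$ onto $\TL_n$.

\begin{lem}\label{fusion}
There is $C=C(r)$ such that for $O\in A_n$, $|\re u|\le1/2$ and $G=X_{n+L-1}(u)\cdots X_n(u)$,
\[\|(1-\E)(GOG^{-1})\|\le Cx^{-C}\tau(u)^L\|O\|.\]
\end{lem}
\begin{proof}
Expanding $O$ in the matrix units of its last step, we may assume $n=1$. Put $\bX_j(u)=X_j(u)X_{j+1}(u+1)$ and $\bG=\bX_L\cdots\bX_1$. This operator on $\cV_{L+2}$ consists of two rows of faces. Since $G(u)^{-1}$ is the transpose of $G(-u)$, (W1) gives, for paths $a,b$ of length $L$,
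\begin{equation}\label{bend}
(GOG^{-1})_{(b,c),(a,c)}=\sum_m\Bigl(\frac{[m][a_L]}{[a_0][c]}\Bigr)^{1/2}\bG_{(b,c,a_L),(b_0,m,a)}\,O_{(b_0,m),(a_0,m)}.
\end{equation}
This remains true if each column has its own parameter.

Let $\Pi_j$ be the value of $\kappa(u)X_j(u)$ at $u=-1$. It is positive semidefinite, with non-zero eigenvalues $[2]$ and $([a-1]+[a+1])/[a]$. Its kernel is spanned by the \emph{cups} $\sum_b([b]/[a])^{1/2}(a,b,a)$. Let $Q_j$ be the orthogonal projection onto the kernel. In \eqref{bend}, applying $\E$ amounts to replacing $\bG$ by $Q_{L+1}\bG$. So it suffices to prove
\begin{equation}\label{fused}
\|\Pi_{L+1}\bG(u)\|\le Cx^{-C}\tau(u)^L.
\end{equation}

The Yang--Baxter equation gives
\begin{equation}\label{push}
\Pi_{j+1}\bX_j(u)=X_j(u+1)X_{j+1}(u)\Pi_j.
\end{equation}
On $\re u=-1/2$ we have $\bX_j^*=X_{j+1}(-u)X_j(-u-1)$. Hence $\bG^*\Pi_{L+1}\bG=\Pi_1$, which proves \eqref{fused} on this line.

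Now turn the two rows upside down. By (W1), $\bG(u)_{(b,c,a_L),(b_0,m,a)}$ equals $\bG(-u)_{(a,c,b_L),(a_0,m,b)}$ up to corner factors. Also $\Pi$ is invariant under reversal of paths. Thus the blocks of $\Pi_{L+1}\bG(u)$ with fixed vertical sides are, up to corner factors, transposes of blocks of $\Pi_{L+1}\bG(-u)$. This proves \eqref{fused} on $\re u=1/2$.

By \eqref{push}, $(1-Q_{L+1})\bG$ is the product of the $L$ operators $(1-Q_{j+1})\bX_j$. Each vanishes at $u=0$, because the range of $X_{j+1}(1)$ consists of cups. By (W3), $\Pi_{L+1}\bG$ vanishes to order $L$ on all of $i\ell\Z$. Divide by the corresponding Blaschke product, whose modulus is $\tau^L$, and apply the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Observables with spectral parameters}
For $\bt\in\R^n$ let $G_L(\bt)=G^{(1)}\cdots G^{(n)}$, where $G^{(k)}=X_{k+L-1}(it_k)\cdots X_k(it_k)$. This unitary moves $n$ lines with parameters $\bt$ through $L$ lines with parameter $0$.

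Let $O\in A_n$ and $L\ge nN$. Move one line at a time. Once a line has gone $N$ steps beyond the support of the operator, apply $\E$; the remaining steps of that line then act trivially. By Lemma \ref{fusion} we obtain $O^{(N)}\in A_{nN}$, independent of $L$, with
\begin{equation}\label{tail}
\|G_L(\bt)OG_L(\bt)^{-1}-O^{(N)}\|\le Cx^{-C}\|O\|\sum_k\tau(it_k)^N.
\end{equation}
Hence $\iota_\bt(O)=\lim_LG_L(\bt)OG_L(\bt)^{-1}$ defines an embedding $A_n\to A$, continuous in $(\bt,x)$. The maps $\iota_\bt$ and $O\mapsto O^{(N)}$ preserve $A^\circ$. At $x=1$ they preserve $\TL$.

The map $\iota_{(0,\dots,0)}$ is the inclusion, and $\iota_{(\bt,t)}$ extends $\iota_\bt$. If $\bt'$ is $\bt$ with $t_j,t_{j+1}$ exchanged, then (W2) and \eqref{tail} give
\begin{equation}\label{exch}
\iota_{\bt'}(XOX^{-1})=\iota_\bt(O),\qquad X=X_j(it_j-it_{j+1}).
\end{equation}
So any two of the algebras $\iota_\bt(A_n)$ lie in a third, by inclusions which depend only on differences of parameters. Therefore
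\[
\beta_s(\iota_\bt(O))=\iota_{(t_1+s,\dots,t_n+s)}(O),\qquad S_t(\iota_\bt(O))=\iota_{(t,\bt)}(1\otimes O)
\]
define an automorphism group $\beta$ of $A$ and commuting endomorphisms $S_t$ of $A^\circ$. They are pointwise continuous in the parameter and in $x$. We have $\beta_sS_t=S_{t+s}\beta_s$, and $\iota_\bt(A_n)$ commutes with $S_{t_1}\cdots S_{t_n}(A^\circ)$. The map $S_0$ is the lattice shift. Finally put
\[\sigma_t={\rm Ad}\bigl([a_0]^{it/2}\bigr)\circ\beta_t,\]
which equals $\beta_t$ on $A^\circ$.

\subsection{The transfer matrix}
Let $x<1$ and let $L$ be even. On closed paths of length $L$ set
\[T_L(u)_{b,a}=\prod_{j=1}^LW(b_{j-1},a_{j-1},a_j,b_j|u).\]
These matrices commute, have period $i\ell$, and satisfy $T_L(u)^*=T_L(1-\bar u)$. The matrix $T_L(0)$ is the cyclic shift. The Hamiltonian is
\[H_L=-\pi^{-1}T_L(0)^{-1}T_L'(0)=-\pi^{-1}\sum_{j\bmod L}X_j'(0).\]
For a joint eigenvalue $f(u)$, let $n(f)$ be its number of zeros per period in $0<\re u<1$.

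\begin{prop}\label{ring}
The following hold as $L\to\infty$, uniformly in $f$ and locally uniformly in $x\in(0,1)$.
\begin{itemize}
\item[(1)] The zeros of $f$ in the strip $0\le\re u\le1$ approach the line $\re u=1/2$. On the strip, $f'/f$ differs by $o(1)$ from the logarithmic derivative of the Blaschke product of these zeros. Moreover $f(0)f(1)=1$.
\item[(2)] Exactly $d=2(r-2)$ eigenvalues, counted with multiplicity, have $n(f)=0$. They equal $\pm1+o(1)$, and $H_L=o(1)$ on them. On all others $H_L\ge{\rm const}\cdot n(f)$.
\end{itemize}
\end{prop}
\begin{proof}
The product $T_L(u)T_L(u+1)$ is the trace of $\bG$ over its vertical sides. By \eqref{bend} with $O=1$, the cups contribute the identity. So \eqref{fused} gives
\begin{equation}\label{inv}
f(u)\overline{f(-\bar u)}=f(u)f(u+1)=1+O\bigl(x^{-C}\tau(u)^L\bigr),\qquad|\re u|\le1/2.
\end{equation}
This locates the zeros. Let $g$ be $f$ divided by its Blaschke product. The function $\log|g|$ is harmonic and periodic, and exponentially small on $\re u=0,1$. By the maximum principle and \eqref{inv}, it is exponentially small on $-1/4\le\re u\le5/4$. This proves (1), and all of (2) except the count.

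By the argument principle and the symmetry $u\mapsto1-\bar u$, $n(f)$ is the winding number of $f$ on $|\zeta|=1$. So the $n(f)$ are the eigenvalues of the normal matrix $(2\pi i)^{-1}\oint T_L^{-1}dT_L$. For large $L$ this matrix is continuous in $x\in[0,x_1]$, by \eqref{tau}, \eqref{inv} and (W3). Hence its multiplicities are constant. At $x=0$ it counts the $j$ with $a_{j-1}\ne a_{j+1}$, and its kernel is spanned by the $d$ paths of period two.
\end{proof}

For a finite multiset $\xi=\{\xi_k\}$ in $(-\ell/2,\ell/2]$ define
\begin{equation}\label{fxi}
f_\xi(it)=\exp\Bigl(2i\sum_k\Bigl(\sum_{m\ge0}\arctan e^{\pi(\xi_k-t-m\ell)}-\sum_{m\ge1}\arctan e^{\pi(t-\xi_k-m\ell)}\Bigr)\Bigr).
\end{equation}
This continues to the Blaschke product with zeros $\frac12+i\xi_k+i\ell\Z$. It has period $i\ell$ exactly when the cardinality $|\xi|$ is even. We call the $\xi_k$ kinks. Let $\gX_x$ be the set of the functions $\pm f_\xi$ with $|\xi|$ even. By Proposition \ref{ring}, every limit of eigenvalues with bounded $n(f)$ lies in $\gX_x$.

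\subsection{Ground states}
Let $\Gamma_L$ be the projection of $\cV_L$ onto the $d$ eigenvectors with $n(f)=0$. A \emph{ground state} $\om_x$ is any weak limit point, as $L\to\infty$, of the states $O\mapsto d^{-1}\tr(\Gamma_LO)$. Let $\Om_x$ be its GNS vector and put $\cK_x=\overline{A^\circ\Om_x}$.

\begin{thm}\label{ground}
\begin{itemize}
\item[(1)] The state $\om_x$ is KMS for $\sigma$.
\item[(2)] The formula $T_x(it)O\Om_x=S_t(O)\Om_x$ defines unitaries on $\cK_x$. They are the values at $u=it$ of $T_x(u)=\int f(u)\,d\sE_x(f)$, for a spectral measure $\sE_x$ on $\gX_x$. For $0\le\re u\le1$ and $O\in A^\circ$,
\begin{equation}\label{borch}
\Delta^{u/2}S_t(O)\Om_x=T_x(u+it)\,\Delta^{u/2}O\Om_x.
\end{equation}
\item[(3)] Let $H_x=-\pi^{-1}T_x(0)^{-1}T_x'(0)$. For $O\in A_n^\circ$, the norm $\|H_x^{1/2}O\Om_x\|$ is bounded as $x\to1$. Moreover $\sE_x(\{1\})X_1'(0)\Om_x=0$.
\end{itemize}
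\end{thm}
\begin{proof}
(1) Let $O,O'\in A_n$ be hermitian, with $n$ even. Let $G(u)$ be $G_L(\bt)$ with every $it_k$ replaced by $u$. For a closed path $a$ and an arbitrary path $b$ of length $L$ set
\[
Z(u)_{b,a}=\bigl([b_0]/[b_L]\bigr)^{u/2}\sum_{p,p'}G(u)_{(b,p'),(p,a)}\,O_{p,p'}.
\]
The sum is the partial trace of $G(u)O$ over paths of length $n$. By \eqref{tail}, $Z(it)=O_t\,T_L(it)^n+o(1)$ uniformly in $t$. Here $O_t$ is a hermitian approximation to $\sigma_t(O)$ supported on the first $L/3$ sites.

Let $\mathsf R$ be reversal of paths followed by complex conjugation. By (W1), $Z(1-\bar u)=\mathsf RZ(u)\mathsf R$, and $\mathsf R$ commutes with $\Gamma_L$. Put $F_L(u)=d^{-1}\tr(O'Z(u)\Gamma_L)$. Since $T_L(it)^n\Gamma_L=\Gamma_L+o(1)$, we get $F_L(it)\to\om_x(O'\sigma_t(O))$ and
\[F_L(1+it)=d^{-1}\tr(O'\,\mathsf RO_t\mathsf R\,\Gamma_L)+o(1).\]
The last trace is real, because $O'$ and $\mathsf RO_t\mathsf R$ commute. The boundary values are bounded and asymptotically equicontinuous, so a subsequence of $F_L$ converges on the closed strip. Schwarz reflection in $\re u=1$ turns the limit into the KMS function.

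(2) Consider the operators $Y=Y\Gamma_L$ on closed paths, with the squared norm $d^{-1}\tr Y^*Y$. Take the ultraproduct of these Hilbert spaces along the sequence defining $\om_x$. It contains $\cK_x$, by $O\Om_x\mapsto(O\Gamma_L)$. Let $T_x(u)$ act on it by $Y\mapsto T_L(u)YT_L(0)^{-1}$. On the subspace with a fixed value of $n(f)$, the joint spectrum lies in $\gX_x$.

For $O\in A^\circ_n$ the commutator $[H_L,O]$ is bounded uniformly in $L$ and in $x\ge1/2$. Hence so is $\limsup_L\tr(O^*H_LO\Gamma_L)$, and the same holds for each fixed $x$. By Proposition \ref{ring}(2), $\cK_x$ lies in the direct sum of the subspaces with fixed $n(f)$.

Applying \eqref{tail} to $1\otimes O$ and taking the partial trace gives $T_L(it)O=S_t(O)T_L(it)+o(1)$. This proves the formula for $T_x(it)$. Equation \eqref{borch} holds for imaginary $u$ because $\beta_sS_t=S_{t+s}\beta_s$, and so it holds on the strip. At $u=1$ it shows that $T_x(it)^{-1}=T_x(1+it)$ preserves $\cK_x$. Thus $\cK_x$ reduces the spectral measure.

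(3) The bound was obtained above. The last vector is represented by $-\pi L^{-1}H_L\Gamma_L$, which tends to zero.
\end{proof}

Since $T_x(0)$ is unitary, $\cK_x$ carries the whole two-sided chain. The observables of the interval $[j,j+n]$ are $T_x(0)^jA_n^\circ T_x(0)^{-j}$.

\medskip\noindent
{\it Remark.} In the language of \cite{FJMMN,K}, $\iota_\bt$ of a matrix unit is a product $\Phi^*\cdots\Phi^*\Phi\cdots\Phi$ of type I vertex operators. Relation \eqref{exch} and the KMS condition are the exchange and cyclicity relations which yield the $q$-KZ equation in \cite[\S6.1]{K}. We use the equation only in this form.

\section{Uniqueness at the Critical Point}
\begin{thm}\label{unique}
At $x=1$, all KMS states for $\sigma$ agree on $\TL$.
\end{thm}
\begin{proof}
Let $\om^-$ be the difference of two such states. We show by induction on $n$ that $\om^-\circ\iota_\bt=0$ on $\TL_n$ for all $\bt\in\R^n$. The case $n=1$ is trivial. Assume it for $n$ and fix $\bt$.

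\emph{Step 1: two functionals.} Consider closed paths of length $2n+2$. Declare them orthogonal, with norm $[b_0]$, where $b_0$ is the initial height. A non-crossing pairing of the steps cuts the disc into regions. Attach to it the sum of the paths which are constant on each region, with the coefficients
\[[b_0]^{-1}\prod_{\text{regions }R}[a_R]^{1-k_R/2},\]
where $k_R$ is the number of arcs bounding $R$. These are the vectors obtained by inserting cups repeatedly. Their span $\cD$ is stable under the $e_j$. Write $\bar p$ for the reversed path. The map
\[O\mapsto|O\rangle=\sum_{p,p'}([p_{n+1}]/[p_0])^{1/2}\,O_{p,p'}\,(p,\bar p')\]
sends $\TL_{n+1}$ bijectively onto $\cD$, and $\TL_n$ onto $Q_{n+1}\cD$.

Let $E\in A_1$ be the matrix unit taking $(a_0,m)$ to $(b_0,m)$. Let $Y\in A_n$ be the matrix unit taking $a'$ to $a$, where $a'_0=b_0$. Put
\[v(E,Y)=\bigl([m][a_n]/[a_0][b_0]\bigr)^{1/2}\,(b_0,m,a,\bar a').\]
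Define linear functionals by
\[
\Lambda(it)|O\rangle=\om^-(\iota_{(\bt,t)}(O)),\qquad\Lambda'(it)\,v(E,Y)=\om^-(\beta_t(E)\,\iota_\bt(Y)),
\]
and restrict them to $\cD$. By the induction hypothesis, $\Lambda Q_{n+1}=0$. So \eqref{exch}, \eqref{bend} and \eqref{push} give, for imaginary $u$,
\begin{equation}\label{glue}
\Lambda'(u)=\Lambda(u)\,R_n(u-it_n)\cdots R_1(u-it_1),\qquad R_j=(1-Q_{j+1})\bX_j=R_j(1-Q_j).
\end{equation}
Explicitly,
\[R_j(w)=-\frac{[w]}{[1+w][1-w]}(1-Q_{j+1})\bigl([1-w]+[w]e_j-[w+1]e_je_{j+1}\bigr).\]
Evaluate this in the irreducible representations of $\TL_3$, which have dimensions one and two. As a map from the range of $1-Q_j$ to that of $1-Q_{j+1}$, its singular values are respectively
\begin{equation}\label{sing}
\Bigl|\frac{[w]}{[1+w]}\Bigr|,\qquad\Bigl|\frac{[w][2+w]}{[1+w][1-w]}\Bigr|.
\end{equation}
Both equal $1$ on $\re w=-1/2$.

\emph{Step 2: continuation.} By the KMS condition, $\Lambda'$ is bounded and holomorphic on $-2\le\re u\le0$, and
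\[\Lambda'(-2+it)\,v(E,Y)=\frac{[b_0]}{[a_0]}\,\overline{\Lambda'(it)\,v(E^*,Y^*)}.\]
The antilinear map $v(E,Y)\mapsto([b_0]/[a_0])v(E^*,Y^*)$ is isometric. It reflects the pairings, so it preserves $\cD$. Hence $\|\Lambda'\|$ is symmetric about $\re u=-1$.

Equation \eqref{glue} continues $\Lambda$ to $-3/4<\re u<0$. The numbers $\Lambda(it)|O\rangle$ are real for hermitian $O$. So $\Lambda$ continues meromorphically across the imaginary axis, and $\|\Lambda\|$ is symmetric about it. The only possible poles are the points $it_j$. They are absent, since $\Lambda$ is bounded on the axis. By \eqref{sing}, $\Lambda$ is bounded on $|\re u|\le1/2$.

\emph{Step 3: the maximum principle.} Set $\psi=\log\|\Lambda'\|$ on $-1\le\re u\le-1/2$ and $\psi=\log\|\Lambda\|$ on $-1/2\le\re u\le0$. Extend $\psi$ by reflection in the lines $\re u\in\Z$. It is bounded above, $e^\psi$ is continuous, and $\psi$ is subharmonic off the lines $\re u\in\frac12+\Z$.

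Just to the right of $\re w=-1/2$, the second value in \eqref{sing} is the larger. So by \eqref{glue}, at a point $-\frac12+it$ where $\psi$ is finite, $\partial\psi/\partial\re u$ jumps by at least $\sum_jk(t-t_j)$, where
\[
k(t)=2\la\re\bigl(\cot\la(\tfrac12+it)-\cot\la(\tfrac32+it)\bigr),\qquad\int_\R k=2(\pi-\la)-2(\pi-3\la)=4\la>0.
\]
Choose $\eta>0$ so small that $k_1(t)=\sum_jk(t-t_j)-\eta e^{-t^2}$ has positive integral. Put
\[\psi_1(u)=\frac1{2\pi}\int_\R k_1(t)\log|\cos\pi(u-it)|\,dt.\]
This function is harmonic off the same lines, and its normal derivative jumps by $k_1$. It tends to $+\infty$ as $|{\rm Im}\,u|\to\infty$.

If $\Lambda\ne0$, then $\psi-\psi_1$ attains a finite maximum, and it does so on one of these lines. At a maximum the jump of the normal derivative is at most zero. But it is at least $\eta e^{-t^2}$. Hence $\Lambda=0$.
\end{proof}

\section{The Scaling Limit}
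\subsection{Convergence}
Choose any ground state $\om_x$ for each $x<1$. Every weak limit point as $x\to1$ is KMS. By Theorem \ref{unique}, $\om_x$ converges on $\TL$ to a state $\om$ which does not depend on the choices. Let $(\cK,\Om)$ be its GNS space, and let $M$ be the von Neumann algebra generated by $\TL$.

For $O\in\TL$ put
\[O_x=\beta_{-\ell/2}(O).\]
By \eqref{tail} and $\tau(i\ell/2)\le e^{-\mu}$, if $O\in\TL_n$ then $O_x$ is within $C_Oe^{-y/n}$ of an observable of the lattice interval $[0,y/\mu]$. Since $\om_x$ is invariant under $\beta$, we have $\om_x(O_x)\to\om(O)$.

We say that $\psi_x\in\cK_x$ converges to $\psi\in\cK$ if $\|\psi_x\|\to\|\psi\|$ and $\langle O_x\Om_x,\psi_x\rangle\to\langle O\Om,\psi\rangle$ for all $O\in\TL$. A bounded family of operators converges \emph{strongly} if it takes convergent vectors to convergent vectors. It converges \emph{weakly} if its matrix elements between convergent vectors converge. Thus $O_x\to O$ strongly. By Sec.\ref{kms}, the modular conjugations also converge strongly.

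Let $\gX$ be the disjoint union of the spaces $\R^n/\mathfrak S_n$ with $n$ even. For $\xi\in\gX$ and odd $s\in\Z$ set
\[
I_s=\sum_ke^{s\pi\xi_k},\qquad H=\tfrac12(I_1+I_{-1}),\qquad P=\tfrac12(I_{-1}-I_1).
\]
So $H$ and $P$ are the energy and momentum of particles of mass one with rapidities $-\pi\xi_k$. At $x=1$, formula \eqref{fxi} reads
\begin{equation}\label{f1}
f_\xi(it)=\exp\Bigl(2i\sum_k\arctan e^{\pi(\xi_k-t)}\Bigr)=\exp\Bigl(-2i\sum_k\arctan e^{\pi(t-\xi_k)}\Bigr).
\end{equation}

\begin{thm}\label{conv}
There is a spectral measure $\sE$ on $\gX$, acting on $\cK$, such that $T(it)=\int f_\xi(it)\,d\sE$ takes $O\Om$ to $S_t(O)\Om$. Regard functions on $\gX$ as operators by means of $\sE$. Then, strongly as $x\to1$,
\begin{align*}
U_x(y):=e^{iy^0H_x/\mu}\,T_x(0)^{\lfloor y^1/\mu\rfloor}&\longrightarrow U(y):=e^{i(y^0H-y^1P)}&&(y\in\R^2),\\
T_x(u)^{\lfloor y/\mu\rfloor}&\longrightarrow e^{-y(H\sin\pi u+iP\cos\pi u)}&&(y\ge0,\ 0\le u\le1).
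\end{align*}
In particular, all correlation functions of translates of the observables $O_x$ converge.
\end{thm}

We need the fact that a kink forces $f$ to move.
\begin{lem}\label{wind}
There is an absolute constant $c_0>0$ with the following property. If $f=\pm f_\xi$ has a kink in $[s-1,s+1]$ modulo $\ell$, then $\int_{s-1}^{s+1}|1-f(it)|^4dt\ge c_0$.
\end{lem}
\begin{proof}
Write $f(it)=e^{-i\vartheta(t)}$, so that $\vartheta'=\sum_{k,m}\pi/\cosh\pi(t-\xi_k-m\ell)$. On the interval, $\vartheta'\ge\pi/\cosh2\pi$, and $\vartheta'$ varies by a factor of at most $e^{2\pi}$. So the set where $|1-f|<\eta$ has measure $O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Conjugate $\cK_x$ by $\Delta^{i\ell/4}$. This replaces $O_x$ by $O$ and $T_x(u)$ by $T_x(u+i\ell/2)$. We work in this frame.

The state $\om$ is invariant under $S_t$, so the $T(it)$ are commuting isometries. Passing to the limit in \eqref{borch} at $u=1$ gives $JT(it)=T(it)^*J$. Hence they are unitary.

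Fix $O\in\TL_n$ and put $m_x=\|\sE_x(\cdot)O\Om_x\|^2$. For $|t|\le\ell/2+2$, formula \eqref{theta} shows that
\[X_j(it)=(\text{a phase})\cdot g_j+O(e^{-2\la|t|}),\qquad g_j=e_j-e^{\pm i\la},\]
where the sign depends on that of $t$. The unitaries $g_j$ satisfy the braid relations. So $g_n\cdots g_1$ conjugates $1\otimes O$ into $O$. By \eqref{exch},
\begin{equation}\label{braid}
\|(T_x(it)-1)O\Om_x\|\le\|S_t(O)-O\|\le C_Oe^{-2\la|t|}\qquad(|t|\le\ell/2+2).
\end{equation}

By Lemma \ref{wind} and \eqref{braid}, the configurations with some $|\xi_k|\ge R$ have $m_x$-measure $O(e^{-4\la R})$. On the other configurations $|\xi|\le H_x\cosh\pi R$, so Theorem \ref{ground}(3) controls the number of kinks. When $\xi$ stays in a compact subset of $\gX$ we have $f_\xi(i\ell/2)\to1$. So by \eqref{braid} the sign is $+$, outside a set whose measure tends to zero.

Thus the $m_x$ are tight on $\gX$, up to a vanishing error. Every limit point has the same moments in the variables $f(it)^{\pm1}$ as the joint spectral measure of the $T(it)$ at $O\Om$. These variables separate the points of $\gX$. This gives $\sE$, and shows that $m_x$ converges. By polarization and density we obtain the following statement.
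\begin{itemize}
\item[$(*)$] Let $F_x$ be uniformly bounded Borel functions on $\gX_x$. Suppose that $F_x(f_\xi)\to F(\xi)$ locally uniformly on $\gX$, with $F$ continuous. Then $\int F_x\,d\sE_x\to\int F\,d\sE$ strongly.
\end{itemize}
Finally, \eqref{fxi} gives
\[f_\xi(u+i\ell/2)=\exp\bigl(-\mu(H\sin\pi u+iP\cos\pi u)+O(\mu^3)\bigr),\]
locally uniformly in $\xi$ and in complex $u$. Now apply $(*)$.
\end{proof}

\subsection{The local algebras}
Let $\cW=\{y^1>|y^0|\}$ and $M(y)=U(y)MU(-y)$. For $b-a\in\cW$, consider the double cone $\cO=(a+\cW)\cap(b-\cW)$ and set
\[\cA(\cO)=M(a)\cap M(b)'.\]

\begin{thm}\label{net}
\begin{itemize}
\item[(1)] The operators $U(y)$ and the modular group $\Delta^{is}$ of $(M,\Om)$ form a representation of the Poincar\'e group, in which $\Delta^{is}$ is the boost of $\cW$ with rapidity $-2\pi s$. The net $\cA$ is isotonous, local and covariant.
\item[(2)] The vacuum $\Om$ is unique up to a scalar. On $\Om^\perp$ we have $H>0$ and $H^2-P^2\ge4$.
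\item[(3)] The algebras $\cA(\cO)$ with $\cO\subset\cW$ generate $M$. The vector $\Om$ is cyclic for every $\cA(\cO)$.
\item[(4)] Every weak limit point of bounded observables of the lattice intervals $[y_1/\mu,y_2/\mu]$ lies in the algebra of the double cone over $(y_1,y_2)$. Such limits with $y_1=0$ generate $M$.
\end{itemize}
\end{thm}
\begin{proof}
(1) We have $T(it)MT(it)^*\subset M$. By \eqref{f1}, for $y\ge0$,
\begin{equation}\label{null}
T(\pm it)^{\lfloor ye^{\pi t}/2\rfloor}\longrightarrow e^{\pm iyI_{\pm1}}\qquad(t\to+\infty).
\end{equation}
These are the translations along the two edges of $\cW$. Hence $M(y)\subset M$ for $y\in\overline\cW$, which gives isotony and locality. The relation $\Delta^{is}T(it)\Delta^{-is}=T(it+2is)$ gives $\Delta^{is}I_{\pm1}\Delta^{-is}=e^{\mp2\pi s}I_{\pm1}$. Covariance follows.

(2) We have $H^2-P^2=I_1I_{-1}\ge|\xi|^2$. So it suffices to show that $T(0)$ fixes only $\C\Om$. Extend $\om$ to a KMS state on $A$, and let $0\le O\in\TL$. A weak limit point $z$ of the Ces\`aro means of $S_0^j(O)$ is central and positive. So $\om(z\,\cdot)$ is a multiple of a KMS state, and Theorem \ref{unique} gives $z\Om=\om(O)\Om$. The mean ergodic theorem finishes the proof.

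(3) Put $\cN(y)=M\cap(e^{iyI_1}Me^{-iyI_1})'$, and let $O\in\TL_n$. Apply \eqref{tail} at $x=1$ with $\bt=(-t,\dots,-t)$, and then apply $\beta_t$. This gives
\[\|O-\beta_t(O^{(N)})\|\le Cn\|O\|\tanh^N(\pi t/2).\]
The operator $\beta_t(O^{(N)})\in M$ commutes with $T(it)^{nN}MT(it)^{-nN}$. Take $N=\lfloor ye^{\pi t}/2n\rfloor$ and let $t\to\infty$. By \eqref{null}, a weak limit point $O_y$ lies in $\cN(y)$, and
\[\|O-O_y\|\le Cn\|O\|e^{-y/n}.\]
So the $\cN(y)$ generate $M$. Each of them lies in some $\cA(\cO)$ with $\cO\subset\cW$.

Let $\psi\perp\cN(y_0)\Om$ and $B\in\cN(y)$. Since $\Delta^{is}\cN(y)\Delta^{-is}=\cN(e^{-2\pi s}y)$, the function $\langle\psi,\Delta^{is}B\Om\rangle$ vanishes for large $s$. It is the boundary value of a holomorphic function, so it vanishes identically. Hence $\psi=0$. Every $\cA(\cO)$ contains a translate of some $\cN(y_0)$.

(4) Up to rounding of the endpoints, these observables commute with the translates of $O_x$ by $y_2$ and of $JO_xJ$ by $y_1$. Both families converge strongly, together with their adjoints. This proves the first claim. The second follows from the localization of $O_x$.
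\end{proof}

\section{Local Fields and the Sum Rule}
\subsection{A potential for the currents}
For $0<x\le1$ define the hermitian elements
\[h(s,t)=\iota_{(s,t)}\bigl(X_1(u)^{-1}X_1'(u)\bigr)\big|_{u=is-it}.\]
By (W2) and \eqref{exch}, $h(s,t)=h(t,s)$. Take the logarithmic derivative of the Yang--Baxter equation with respect to the parameter of the first line. This gives the following form of Sutherland's equation \cite{Suth}:
\[(1-S_{t'})\,h(s,t)=(1-S_t)\,h(s,t').\]
Write the Hilbert space as a direct integral over the spectral measure. It follows that there is a measurable section $\varphi_x$ over the set $\{f\ne1\}$, not necessarily square integrable, such that on this set
\begin{equation}\label{pot}
h(s,t)\Om_x=(1-f(is))(1-f(it))\,\varphi_x.
\end{equation}
We omit the subscript when $x=1$. Since $\beta_ah(s,t)=h(s+a,t+a)$, the section is boost invariant. So is the measure $\nu_x$ which its squared norm defines on $\{|\xi|\ge2\}$. Lemma \ref{wind} and \eqref{pot} give
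\begin{equation}\label{window}
\nu_x(\text{some kink lies in }[s-1,s+1])\le2\|X_1'(0)\|^2/c_0.
\end{equation}
In particular $\nu(H\le R)=O(\log R)$. For a test function $g$ write $\hat g=\int g(y)U(y)\,d^2y$.

\begin{thm}\label{fields}
Let $p$ be a real polynomial in the $iI_s$ without constant and linear terms. Let $g\in C_c^\infty(\cO)$ be real. Then there is a closed symmetric operator affiliated with $\cA(\cO)$ which takes $\Om$ to $\hat g\,p\,\varphi$.
\end{thm}
The pairs $p=I_sI_1,\ I_sI_{-1}$ are conserved currents, since the light-cone derivatives act by multiplication by $iI_{\mp1}$. The stress tensor is given by $T_{00}\leftrightarrow P^2/\pi$, $T^{01}\leftrightarrow HP/\pi$ and $T_{11}\leftrightarrow H^2/\pi$.

\begin{proof}
Regard \eqref{f1} as a function of $w=e^{-\pi t}$, or of $w=e^{\pi t}$. Its derivative of order $j$ is $O(H^j)$, uniformly for $w\ge0$. Each $iI_s$ is a real polynomial without constant term in the derivatives at $w=0$. So we may assume that $p$ is a product of at least two such derivatives.

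Replace each derivative by a difference quotient of step $\eta$. This is a real combination of functions $f(it)-1$, with $|t|\to\infty$ as $\eta\to0$. By \eqref{pot}, the resulting product applied to $\varphi$ is $B_\eta\Om$, for a hermitian $B_\eta\in\iota_\bt(\TL_N)$. Here $N$ is fixed and all $|t_k|\to\infty$, so $T_\eta=\prod_kT(it_k)\to1$ strongly.

Put $B_\eta(g)=\int g(y)U(y)B_\eta U(-y)\,d^2y$. It commutes with $M(a)'$ and with $T_\eta M(b)T_\eta^*$. By \eqref{window} and dominated convergence, $B_\eta(g)\Om\to\psi:=\hat gp\varphi$.

Let $Y=Y_1Y_2$ with $Y_1\in M(a)'$ and $Y_2\in M(b)$. The operators $Y_1T_\eta Y_2T_\eta^*$ commute with $B_\eta(g)$, and they tend to $Y$ strongly together with their adjoints. Hence $\langle Y\Om,\psi\rangle=\langle\psi,Y^*\Om\rangle$. This extends to all $Y\in\cA(\cO)'$. So $Y\Om\mapsto Y\psi$ is a well defined symmetric operator, and its closure is affiliated with $\cA(\cO)$.
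\end{proof}

\subsection{The central charge}
The energy density of $H_L$ is $-X_j'(0)/\pi$. Its rescaled and smeared version is
\[
T^x_{00}(g)=-\frac1{\pi\mu}\sum_{y^1\in\mu\Z}\int g(y)\,U_x(y)X_1'(0)U_x(y)^{-1}\,dy^0.
\]
The following proposition is proved in Appendix A.
\begin{prop}\label{var}
As $x\to1$, the total mass of $\nu_x$ is $\pi c\,\ell/48+o(1)$, with $c$ as in \eqref{c}.
\end{prop}

\begin{thm}\label{sumrule}
For $g\in C_c^\infty(\R^2)$, the vector $T_{00}^x(g)\Om_x$ converges to $T_{00}(g)\Om$. There is a measure $dc(m)$ on $[2,\infty)$ such that
\[
\|T_{00}(g)\Om\|^2=\frac1{48\pi^2}\int dc(m)\int_\R(m\sinh\theta)^4\,|\hat g(m\cosh\theta,m\sinh\theta)|^2\,d\theta,
\]
\[\int dc(m)=1-\frac6{r(r-1)}.\]
\end{thm}
\begin{proof}
We use the frame of the proof of Theorem \ref{conv}. There the lattice shift is $f(i\ell/2)=e^{-ik}$ with $|k|\le\pi$. The rescaled lattice energy $\tilde H$ is at least ${\rm const}\cdot\sum_j\cosh\pi\xi_j$. By Theorem \ref{ground}(3), \eqref{pot} and Poisson summation,
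\[
T^x_{00}(g)\Om_x=-\frac{(1-e^{-ik})^2}{\pi\mu^2}\sum_{j\in\Z}\hat g\bigl(\tilde H,(k+2\pi j)/\mu\bigr)\,\varphi_x.
\]
The multiplier is $O((1+\tilde H)^{-N})$ for every $N$, uniformly in $x$. By \eqref{window} we may restrict $\xi$ to a compact set. For the sign $-$, including $f=-1$, we have $|k|\to\pi$ and the multiplier tends to zero. For the sign $+$ it tends to $P^2\hat g/\pi$. On a compact set, $\varphi_x$ is a finite sum of vectors $h(s,s)\Om_x$ multiplied by convergent continuous functions. So $(*)$ proves the convergence.

By boost invariance, the image of $\nu$ under $(H,P)$ has the form $dc(m)\,d\theta/48$. This gives the first formula.

Choose a continuous $\chi\ge0$, supported in $[-1,1]$ and with integral one. Put $F(\xi)=|\xi|^{-1}\sum_k\chi(\xi_k)$. The integral of $F$ over all translates of $\xi$ is one. Boost invariance therefore gives
\[
\int F\,d\nu=\frac\pi{48}\int dc(m),\qquad\int F\,d\nu_x=\frac1\ell\int d\nu_x.
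\]
Let $w(f)=\int_{-1}^1|1-f(it)|^4dt$. By Lemma \ref{wind}, $F/w$ is bounded. By \eqref{pot}, $w\,d\nu_x$ is the integral over $t\in[-1,1]$ of the spectral measures of the convergent vectors $h(t,t)\Om_x$, restricted to $|\xi|\ge2$. So $(*)$ gives $\int Fd\nu_x\to\int Fd\nu$. Now use Proposition \ref{var}.
\end{proof}

\noindent
{\it Remark.} The normalization of $dc(m)$ is that of \cite{CFL}, in which a free Majorana fermion has total mass $1/2$ and a free boson has total mass $1$. In particular the limit theory is not trivial. For $r\ge5$ its central charge lies strictly between these two values.

\appendix
\section{Proof of Proposition \ref{var}}
We show that $-\varphi_x$ is the corner Hamiltonian applied to the vacuum. We then show that this operator has the spectrum predicted by the corner transfer matrix method \cite{Bax,ABF}. Let $\cM$ be the von Neumann algebra generated by $A$ in the state $\om_x$, and put $\sE_0=\sE_x(\{\pm1\})$.

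\subsection{Phases}
If $\xi\ne\emptyset$, then $|f_\xi(1/2)|=\prod_k\tau(i\xi_k)\le x^\delta$. Averaging over the unitary group of $A_j$ shows that $A_j'\cap\cM$ is the strong closure of $S_0^j(A^\circ)$. So \eqref{borch} and Kaplansky's density theorem give
\begin{equation}\label{gap0}
\|\Delta^{1/4}(1-\sE_0)Y\Om_x\|\le x^{\delta j}\|Y\|\qquad(Y\in A_j'\cap\cM).
\end{equation}
Hence $\sE_0$ fixes $z\Om_x$ for every central $z$. Conversely, $S_0^{2j}(O)\Om_x\to\sE_0O\Om_x$ weakly, and the weak limit points of $S_0^{2j}(O)$ are central. So the range of $\sE_0$ is the closed span of the vectors $z\Om_x$.

Let $z$ be a central projection. Approximate it strongly by a local $O\in A^\circ$ with $0\le O\le1$. Then $d^{-1}\tr(\Gamma_LO\Gamma_L)\to\om_x(O)$ and $d^{-1}\tr(\Gamma_LO\Gamma_L)^2\to\|\sE_0O\Om_x\|^2$. Both limits are close to $\om_x(z)$, so $\Gamma_LO\Gamma_L$ is close to a projection. Thus $d\,\om_x(z)\in\Z$.

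It follows that $\om_x$ is the average of $d$ factorial KMS states $\phi$, possibly repeated. We call them phases. In the GNS representation of each of them, \eqref{gap0} gives
\begin{equation}\label{gap}
\|\Delta^{1/4}(Y-\phi(Y))\Om_\phi\|\le\sqrt d\,x^{\delta j}\|Y\|\qquad(Y\in A_j'\cap\cM_\phi).
\end{equation}
Conversely, a KMS state which satisfies \eqref{gap} for $Y\in S_0^j(A^\circ)$ and all $j$ is factorial.

We claim that $\cM_\phi$ has type I. An injective factor with separable predual which is not of type I is isomorphic to its tensor product with the hyperfinite II$_1$ factor. This is part of the classification of Connes, Krieger and Haagerup \cite[Ch.~XVIII]{Tak}. If $\cM_\phi$ were such a factor, it would contain hermitian unitaries $w_k$ which asymptotically commute with each of its elements, with $\phi(w_k)\to0$ and $(1-J)w_k\Om_\phi\to0$. Then
\[\|\Delta^{1/4}w_k\Om_\phi\|^2=\langle w_k\Om_\phi,Jw_k\Om_\phi\rangle\to1.\]
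Averaging $w_k$ over the unitary group of $A_j$ contradicts \eqref{gap} for large $j$. So $\cM_\phi=B(\cH)$ and $\phi=\tr(\rho\,\cdot)$, with $\rho$ injective.

\subsection{The corner Hamiltonian}
Take a smooth compactly supported function $w$ on $[0,\infty)$ with $w(y)=y$ for $y\le1$. Put
\[K_N=-\sum_{j\ge1}Nw(j/N)X_j'(0).\]
By \eqref{pot} and summation by parts, $K_N\Om_x=-(1+r_N)\varphi_x$, where
\[|r_N|\le C\min\bigl(1,\,1/(N|1-f(0)|)\bigr).\]
The measure $\nu_x$ is finite, by \eqref{window}. Boost invariance and the proof of Lemma \ref{wind} give $\nu_x(|1-f(0)|<\eta)=O(\eta)$. Hence $K_N\Om_x\to-\varphi_x$, locally uniformly in $x$ and uniformly in the ground state.

In a phase, $\varphi_x$ becomes a Hilbert--Schmidt operator. It commutes with $\rho$, by boost invariance. So $K_N$ converges on each eigenspace of $\rho$ to a hermitian operator on that eigenspace. These operators define a self-adjoint $K$ with $K\rho^{1/2}=-\varphi_x$, and $e^{itK_N}\to e^{itK}$ strongly.

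By \eqref{tail}, the generator of $\beta$ equals $-i[K_N,\cdot\,]$ on $A_N$. The local elements are a core for it, because their images under $\beta_t$ have exponentially small tails. By the Trotter--Kato theorem, $\beta_t={\rm Ad}\,e^{-itK}$. Therefore $\rho\propto[a_0]e^{-2K}$, and
\begin{equation}\label{mass}
\int d\nu_x=\|(1-\sE_0)\varphi_x\|^2=\frac1d\sum_\phi{\rm Var}_\phi(K).
\end{equation}

By (W3), the group ${\rm Ad}(x^{it\gamma_{a_0}})\circ\beta_t$ has period $2\ell$. Hence
\[K=\ep(D-\gamma_{a_0})+{\rm const},\qquad\rho\propto\Theta(x^{2a_0})\,x^{2D},\]
where $D$ has integer spectrum with minimum $0$. Let $m_{a,n}$ be the dimension of the space where $a_0=a$ and $D=n$.

\subsection{Independence of the temperature}
We use the following consequence of the quasi-locality of the spectral flow \cite{BMNS}. Consider $C^1$ families of finite range Hamiltonians whose local terms and their derivatives are uniformly bounded. Suppose that a spectral projection $\Gamma_L(x)$ is separated from the rest of the spectrum by a uniform gap. Then, for local $O$, $\tr(\Gamma_LO)/\tr\Gamma_L$ is Lipschitz in $x$, uniformly in $L$.

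By Proposition \ref{ring} this applies to $H_L$. So every ground state belongs to a continuous family $\om_x$, $0<x<1$. Limits of phases are KMS and satisfy \eqref{gap}, so they are factorial. Thus the unordered $d$-tuple of phases is continuous in $x$.

The joint law of $(a_0,K)$ is continuous with it. Indeed, since $K$ commutes with $\rho$, Duhamel's formula gives
\[\|(e^{itK_N}-e^{itK})\rho^{1/2}\|_2\le|t|\,\|(K_N-K)\rho^{1/2}\|_2.\]
The atoms of this law have masses proportional to $\Theta(x^{2a})x^{2n}m_{a,n}$. Hence, after a common shift of $n$, the ratios of the $m_{a,n}$ to a fixed non-zero one are locally continuous in $x$. They are rational, so they are locally constant. Therefore the set of arrays $(m_{a,n})$, taken up to a scalar factor and a shift of $n$, does not depend on $x$.

\subsection{The limit $x\to0$}
Take phases $\phi$ along a sequence $x\to0$. We have $\om_x(X_1'(0))=0$, and $\om_x$ is shift invariant. By (W3), $\om_x(a_j\ne a_{j+2})\to0$. For a function $Y$ of $a_0$, the vector $Y\Om_x$ is fixed by $\Delta$ and is close to $S_0^2(Y)\Om_x$. So $(1-\sE_0)Y\Om_x\to0$ by \eqref{gap0}, and the same holds for its shifts. Hence, along a subsequence, $\phi$ concentrates on one path $e$ which alternates between two heights $m$ and $m+1$.

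Let $q\in A_1$ be the projection onto $(e_0,e_1)$. Let $w$ be a hermitian unitary commuting with $\rho$. Then $qwq=qY$ for a hermitian contraction $Y\in A_1'\cap\cM_\phi$, and $(w-Y)\rho^{1/2}\to0$ uniformly in $w$. By \eqref{gap}, $|\phi(w)|\to1$ uniformly in $w$. This forces $\|\rho\|\to1$. The top eigenvector $v$ of $\rho$ has $D=0$ for small $x$.

Fix $n$, and $j>\max(n,n/\delta)$. For unit vectors $v_1,v_2$ with $D\le n$, \eqref{gap} gives
\begin{equation}\label{low}
|\langle v_1,(Y-\phi(Y))v_2\rangle|\le Cx^{\delta j-n}\|Y\|\qquad(Y\in A_j'\cap\cM_\phi).
\end{equation}
Decompose $\cH=\bigoplus_b\cV_j^b\otimes\cH^b$ under $A_j$, where $\cV_j^b$ is spanned by the paths ending at $b$. Then $v=e\otimes v'+o(1)$ for a unit vector $v'$. Apply \eqref{low} to the projection $Y$ onto $\cV_j^{e_j}\otimes v'$, for which $\phi(Y)\to1$. It shows that the space $\{D\le n\}$ lies within $o(1)$ of the span of the vectors $E_{p,e}v$. Here $E_{p,e}\in A_j$ are the matrix units.

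These vectors are asymptotically orthonormal. By (W3), \eqref{tau} and \eqref{tail}, they are asymptotic eigenvectors of $e^{isD}$, uniformly in $s$. The eigenvalue of $D$ is
\[D(p)=\sum_{i\ge1}i\,(1-\delta_{p_{i-1},p_{i+1}}),\]
where $p$ is continued by $e$. So for small $x$, $m_{a,n}$ is the number of paths which start at $a$, eventually agree with $e$, and have $D(p)=n$. By the preceding subsection, every phase at every $x$ has such an array, up to a scalar factor.

\subsection{The variance}
The generating function of these paths is evaluated in \cite[\S2]{ABF}:
\[
\sum_pq^{D(p)/2}=\frac{q^{(a-m)(a-m-1)/4}}{(q;q)_\infty}\sum_{k\in\Z}\Bigl(q^{r(r-1)k^2+(rm-(r-1)a)k}-q^{(rk+a)((r-1)k+m)}\Bigr).
\]
Multiply it by $q^{-\gamma_a/2}$. Up to a power of $q$ independent of $a$, the result is the Virasoro character $\chi_{m,a}(q)$ of central charge \eqref{c}. Hence
\[
{\rm Var}_\phi(K)=\frac{\partial^2}{\partial s^2}\log\sum_{a\equiv e_0\ (2)}[a]\,\chi_{m,a}(e^{-2s\ep})\Big|_{s=2}.
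\]
By Poisson summation,
\[\chi_{m,a}(e^{-2s\ep})=C_{m,a}\,e^{\pi^2c/12s\ep}(1+o(1)),\qquad C_{m,a}>0,\]
uniformly for complex $s$ near $2$. So ${\rm Var}_\phi(K)=\pi^2c/48\ep+o(1)$. Together with \eqref{mass} this proves Proposition \ref{var}.\qed

\end{document}
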